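\documentclass[oneside]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\odd}{\bar{\mathbf{1}}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\lie}[1]{\mathfrak{#1}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}

\begin{document}

\title[Killing--Cartan classification in tensor categories]{Killing--Cartan classification for Lie algebras in tensor categories}
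\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the central simple Lie algebras with nondegenerate Killing form in an arbitrary symmetric tensor category over $\C$, assuming neither semisimplicity nor moderate growth. Each of them is a twisted form of $\lie{sl}(X)$, of $\lie{so}(X)$, or of one of $G_2$, $F_4$, $E_6$, $E_7$, $E_8$, $G(3)$, $F(4)$. Apart from these seven, they therefore all come from Deligne's categories $\Rep(GL_t)$ and $\Rep(O_t)$. The main step is to show that such a Lie algebra always acquires a long root vector after a faithfully flat base change. As an application we find exactly which dimensions occur in the exceptional series.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\cC$ be a \emph{tensor category}, that is, a $\C$-linear abelian rigid symmetric monoidal category with objects of finite length and $\End(\one)=\C$. The basic examples that do not come from supergroups are Deligne's categories $\Rep(GL_t)$, $\Rep(O_t)$ and $\Rep(Sp_t)$ for $t\notin\mathbb Z$, see \cite{De07}.

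Etingof \cite{Et} proposed to develop Lie theory in these categories. Pakharev \cite{Pa} proved the Weyl--Kac and Garland formulas for their affine Lie algebras, and obtained the Nekrasov--Okounkov formula from the case $GL$. Similar formulas exist for the exceptional Lie algebras \cite{We06}, and Deligne \cite{De96} and Vogel \cite{Vo99} proposed further categories that would explain such uniformity. This raises a basic question: which simple Lie algebras exist in tensor categories?

If $\cC$ has moderate growth, the answer follows from the theorems of Deligne \cite{De02} and Kac \cite{Kac}. In general a Lie algebra $\g$ in $\cC$ may have no elements, so it has no Cartan subalgebra or roots, and dimensions are arbitrary complex numbers. Simple algebras in $\Rep(S_t)$ are studied in \cite{HK}, and the general theory of Lie algebras in tensor categories is developed in \cite{ACE}. Computer calculations of Thurston \cite{Th} and Westbury \cite{We26} rule out two smaller conjectural series, and \cite[Remark 1.9]{MST} reports computational evidence of Vogel against Deligne's. Numerical conditions alone leave many candidates, including $47$ of negative dimension \cite{Mk}.

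We answer the question for central simple Lie algebras with nondegenerate Killing form. The difficulty is to produce one long root vector. We look at the spectrum of the split Casimir operator on $S^2\g$. If it leaves the real segment $[-1,0]$, we show that the Cartan powers of an extreme eigenvalue never vanish, and a root vector can then be adjoined. A spectrum inside the segment is ruled out by a different argument, which counts invariants of $\g^{\otimes n}$.

Section \ref{sec:prelim} fixes the language of base change. Section \ref{sec:extremal} is the core of the paper and constructs the root vector. Section \ref{sec:explicit} identifies the Lie algebra and treats the exceptional series.

We call $\g\neq0$ \emph{central simple} if $\ad\g$ generates the unital associative algebra $\g\otimes\g^*$. We assume that $\cC$ contains an odd line, which can be arranged by passing to $\cC\boxtimes\mathrm{sVec}$. Then the symplectic Lie algebras are among the orthogonal ones.

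\begin{theorem}\label{thm:main}
Let $\g$ be a central simple Lie algebra in $\cC$ with nondegenerate Killing form. There is a nonzero commutative algebra $R$ in $\operatorname{Ind}\cC$ such that the Lie algebra $R\otimes\g$ over $R$ is isomorphic to one of the following:
\begin{enumerate}
\item $\lie{sl}(X)$, for a dualizable $R$-module $X$ of nonzero dimension;
\item $\lie{so}(X)$, for a dualizable $R$-module $X$ with a nondegenerate symmetric form;
\item $R\otimes\s$, where $\s$ is one of $G_2$, $F_4$, $E_6$, $E_7$, $E_8$, $G(3)$, $F(4)$.
\end{enumerate}
\end{theorem}

In the first two cases, the universal property of Deligne's categories shows that $R\otimes\g$ is the image of $\lie{sl}_t$ or $\lie{so}_t$ under a tensor functor, where $t=\dim X$. So the families treated in \cite{Et,Pa} are the only ones. The exceptional series is defined by a quartic identity, and we can list its members.

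\begin{corollary}\label{cor:exc}
Let $\g\ne0$ be a Lie algebra in $\cC$ with nondegenerate Killing form $B$, and suppose that $\tr(\ad x)^4=c\,B(x,x)^2$ for some $c\in\C$. Then
\[
\dim\g\in\{1,\ 3,\ 8,\ 14,\ 28,\ 52,\ 78,\ 133,\ 248\}.
\]
\end{corollary}

These values are attained by $\lie{osp}(1|2)$, $A_1$, $A_2$, $G_2$, $D_4$, $F_4$, $E_6$, $E_7$, $E_8$. The semisimple category over $\mathbb Q(\lambda)$ conjectured in \cite{De96} would give a transcendental dimension, so it does not exist. Neither does a member of dimension $190$ or of negative dimension. We make no claim about Lie algebras with degenerate Killing form, or about categories with infinite-dimensional Hom spaces.

Several ingredients have earlier sources. Adjoining vectors is Deligne's device \cite{De02}. The crossing relation is close to the ladder identities of Vogel and Kneissler \cite{Vo11,Kn}. The expression \eqref{eq:D} is modelled on the operators of Astashkevich and Brylinski \cite{AB}, and for ordinary Lie algebras \eqref{eq:ck} is a form of the dimension formula of Landsberg and Manivel \cite{LM}. Taking ordinary traces on multiplicity spaces goes back to Vafa \cite{Va}, and the algebra $\mathcal B$ in Section \ref{sec:growth} is the one of Kostant and Garland \cite{Ko,Ga}. The final identification follows the pattern of the theory of root-graded Lie algebras \cite{BM}.

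\section{Preliminaries}\label{sec:prelim}

We write morphisms as formulas in elements. A formula that is polynomial in a letter stands for its polarization. Each such formula is an equality of morphisms, and no signs appear.

\subsection{Extensions}

Denote the odd line by $\odd$. An \emph{extension} is a nonzero commutative algebra $R$ in $\operatorname{Ind}\cC$ such that $K=\Hom(\one,R)$ is an algebraically closed field and $\Hom(\odd,R)=0$. Every nonzero commutative algebra maps to an extension: divide by a maximal ideal, and extend the resulting field of invariants to its algebraic closure.

The words ``after an extension'' mean that we replace $R$ by an $R$-algebra which is an extension, and apply base change to all modules. We keep the notation $\one,\odd,\g$ for the resulting modules. Morphisms between finite sums of even and odd lines are matrices over $K$.

The next two lemmas are variants of \cite[Section 2]{De02}.

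\begin{lemma}\label{lem:adjoin}
Let $X$ be a dualizable $R$-module, and let $A$ be a graded quotient algebra of $S(X^*)$ with $A_k\neq0$ for all $k$. After an extension there are morphisms $x\colon\one\to X$ and $y\colon X\to\one$ such that $yx=1$ and $x$ satisfies the equations defining $A$.
\end{lemma}

\begin{proof}
Let $\ell\colon\one\to A_1\otimes X$ be the canonical element. We need the algebra $(A\otimes S(X))/(\ell-1)$ to be nonzero. It is the colimit of the modules $A_k\otimes S(X)$ under multiplication by $\ell$. As $\one$ is compact, it vanishes only if $\ell^k=0$ for some $k$. But $\ell^k$ corresponds to the projection $S^kX^*\to A_k$.
\end{proof}

\begin{lemma}\label{lem:lines}
Let $X$ be a dualizable $R$-module and $m\geq0$. After an extension, either $\one^{\oplus m}$ is a direct summand of $X$, or $X$ is a finite sum of even and odd lines.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:adjoin} we can split off even lines until we have $m$ of them or the complement is killed by some $S^k$. In the second case we split off odd lines in the same way, and there are fewer than $k$ of them. The final complement $X'$ is killed by a symmetric and an exterior power, hence by all Schur functors of large degree. So a tensor power of $X'$ vanishes. Since $X'$ is a summand of $X'\otimes X'^*\otimes X'$, we get $X'=0$.
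\end{proof}

\subsection{The split Casimir operator}

Until Section \ref{sec:exc}, $\g$ is as in Theorem \ref{thm:main}, and $d=\dim\g$. We use the form $(\,,)=B/2h$, where $B$ is the Killing form and $h\in\C^\times$ will be chosen later. Let $\iota=\sum e_i\otimes e^i\colon\one\to\g\otimes\g$ be the dual copairing. The Casimir operator $\sum\ad e_i\ad e^i$ equals $2h$ on $\g$. Put
\[
\Omega=\sum\ad e_i\otimes\ad e^i,\qquad \Pi(u\otimes v)=(u,v)\iota,\qquad \tau_z=\sum[z,e_i]\otimes e^i .
\]
The tensor $\tau_z$ is skew, and its bracket is $2hz$. Invariance of the form and the Jacobi identity give
\begin{equation}\label{eq:basic}
\Omega\iota=-2h\iota,\qquad \Omega(u\otimes v-v\otimes u)=-\tau_{[u,v]},\qquad \Omega\tau_z=-h\tau_z .
\end{equation}
So $\g=[\g,\g]$, and $\Lambda^2\g=\tau(\g)\oplus\ker\Omega$ with $\tau(\g)\cong\g$. Under $\g\otimes\g\cong\g\otimes\g^*$, the tensor $\Omega(u\otimes u)$ corresponds to $-(\ad u)^2$.

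Central simplicity has two consequences that we use. First, a subobject of $\g\otimes\g$ on which $\g$ acts trivially commutes with all of $\g\otimes\g^*$, so it lies in the image of $\iota$. In particular, equivariant endomorphisms of $\g$ are scalars. Second, after any extension, an ideal of $\g$ containing a direct summand $\one$ is all of $\g$.

\subsection{Two cited theorems}

\begin{theorem}[{\cite[Theorem 4.1]{CSUW}}]\label{thm:csuw}
A Lie algebra $\lie a$ over a field $K$ of characteristic zero is finite-dimensional if it is generated by finitely many elements $x$ with $[x,[x,\lie a]]\subset Kx$.
\end{theorem}

\begin{theorem}[\cite{Kac}]\label{thm:kac}
Over an algebraically closed field of characteristic zero, a finite-dimensional simple Lie superalgebra with nondegenerate Killing form is $\lie{sl}(m|n)$ with $m\ne n$, or $\lie{osp}(m|2n)$, or one of $G_2$, $F_4$, $E_6$, $E_7$, $E_8$, $G(3)$, $F(4)$.
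\end{theorem}

\section{Existence of extremal elements}\label{sec:extremal}

\subsection{The crossing relation}

Let $\cF$ be the space of invariant forms $T(u,v,w,z)$ on $\g$ that are symmetric in $u,v$, symmetric in $w,z$, and symmetric under exchanging the two pairs. We identify $\cF$ with the self-adjoint equivariant endomorphisms of $S^2\g$. They all commute with $\Omega$. For example, $\Omega(u,u,v,v)=([u,v],[u,v])$. Define
\[
(JT)(u,v,w,z)=T(u,w,v,z)+T(u,z,v,w).
\]
Direct substitution gives
\begin{equation}\label{eq:J}
J^2=J+2,\qquad J1=1+\Pi,\qquad J\Pi=2,\qquad J\Omega=-\Omega .
\end{equation}
Define scalars $a(T)$ and $\kappa(T)$ by
\[
2\sum T(u,e_i,w,e^i)=a(T)(u,w),\qquad \kappa(T)=-a(\Omega T)/2h .
\]
We have $a(1)=d+1$ and $a(\Omega)=2h$. In particular $\Omega\neq0$ on $S^2\g$.

\begin{lemma}\label{lem:cross}
For $T\in\cF$ we have $\kappa(JT)=-\kappa(T)$ and
\begin{gather}
2\sum T(u,[z,e_i],w,e^i)=\kappa(T)\,(z,[w,u]),\label{eq:three}\\
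J(\Omega T)+(\Omega+2h)(J-1)T=\kappa(T)\,\Omega .\label{eq:cross}
\end{gather}
\end{lemma}

\begin{proof}
Since $\tau_z$ is skew, the left side of \eqref{eq:three} is skew in $u,w$, and it changes sign when $T$ is replaced by $JT$. It defines an equivariant map $\Lambda^2\g\to\g$. This map kills $\ker\Omega$, where the Casimir operator is $4h\ne2h$. So it is a multiple of the bracket. To find the multiple, put $z=e_j$, replace $u$ by $[e^j,u]$ and sum over $j$. The left side becomes $a(\Omega T)(u,w)$, while $(z,[w,u])$ becomes $-2h(u,w)$.

It suffices to check \eqref{eq:cross} at $(x,x,u,u)$. Let $\Omega_{ij}$ denote $\Omega$ acting on the $i$-th and $j$-th arguments. Invariance gives $(\Omega_{12}+\Omega_{13}+\Omega_{14})T=-2hT$, and we evaluate this at $(x,u,x,u)$. The first two terms and the right side give the values at $(x,x,u,u)$ of
\[
\tfrac12J(\Omega T),\qquad \tfrac12\Omega JT,\qquad -hJT .
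\]
In the third term, write $\Omega(x\otimes u)=\Omega(u\otimes x)-\tau_{[x,u]}$. The first part is $\Omega_{14}T$ at $(u,u,x,x)$. There it equals $\Omega_{13}T$, hence $-\frac12(\Omega+2h)T$. By \eqref{eq:three} the second part is $-\frac12\kappa(T)\Omega$. Adding up gives \eqref{eq:cross}.
\end{proof}

If $z$ is not an eigenvalue of $\Omega$ on $S^2\g$, put $T_z=\Omega(z-\Omega)^{-1}\in\cF$.

\begin{lemma}\label{lem:res}
Suppose that neither $z$ nor $z'=-2h-z$ is an eigenvalue of $\Omega$ on $S^2\g$, and that $z\notin\{-h,-2h/3,-4h/3\}$. Put $\zeta=a(T_z)$. Then
\[
JT_z=\frac{z+2h}{2(z+h)}\,T_z+\frac{z\,(h+(z+h)\zeta)}{2h(z+h)}\,T_{z'},
\qquad\text{and}\qquad h+(z+h)\zeta\neq0 .
\]
\end{lemma}

\begin{proof}
We have $\Omega T_z=zT_z-\Omega$, so $\kappa(T_z)=1-z\zeta/2h$. Now \eqref{eq:cross} reads
\[
(\Omega-z')JT_z=(z+2h)T_z-(1+z\zeta/2h)\,\Omega .
\]
The formula follows from $(\Omega-z')T_z=(z-z')T_z-\Omega$ and $(\Omega-z')T_{z'}=-\Omega$.

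If $h+(z+h)\zeta=0$, then $T_z\ne0$ is an eigenvector of $J$. By \eqref{eq:J} its eigenvalue $(z+2h)/(2z+2h)$ is $2$ or $-1$. This gives $z=-2h/3$ or $z=-4h/3$.
\end{proof}

\subsection{Cartan powers}

Let $\Sigma$ be the spectrum of $\Omega/2h$ on $S^2\g$. It is finite, does not depend on $h$, and contains $-1$. The convex function $\nu(z)=|z|+|z+1|$ is invariant under $z\mapsto-1-z$. Its minimum is $1$, attained exactly on $[-1,0]$.

If $\Sigma\not\subset[-1,0]$, choose $\sigma\in\Sigma$ with $\nu(\sigma)$ maximal. Otherwise put $\sigma=-1$. \emph{We now fix $h=1/\sigma$}, so that $2$ is an eigenvalue of $\Omega$ on $S^2\g$.

For every $k\geq2$, convexity gives $\nu(k\sigma)>\nu(\sigma)$. So $k\sigma$ and $-1-k\sigma$ lie outside $\Sigma\cup[-1,0]$, and Lemma \ref{lem:res} applies to $z=2k$. Moreover,
\begin{equation}\label{eq:nonzero}
h+m\neq0\quad\text{for every integer }m\geq1,\text{ unless }h=-1\text{ and }m=1 .
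\end{equation}

Identify $u\in\g$ with the linear function $(x,u)$ of a variable $x\in\g$. Let $\cR\subset S^2\g$ be the sum of the images of $\Omega-2$ and $\iota$, and put $A=S(\g)/(\cR)$. Writing $X=\ad x$, the equations defining $A$ are
\begin{equation}\label{eq:extremal}
X^2u=-2(x,u)x,\qquad (x,x)=0 .
\end{equation}
The Lie algebra $\g$ acts on $A$ by derivations $L_z$ with $L_zx=[x,z]$. We regard $A_k\otimes\g$ as the $\g$-valued functions of $x$ of degree $k$, and define
\[
MF=\sum[e_i,L_{e^i}F],\qquad \nabla\phi=\sum(L_{e^i}\phi)\,e_i,\qquad \dv F=\sum L_{e^i}(e_i,F).
\]
Then $\nabla(x,u)=[u,x]$ and $M(\phi F)=\phi MF+[\nabla\phi,F]$. A tensor $r\in\g\otimes\g$ defines a linear function $F_r$ by $F_{u\otimes v}=(x,u)v$, and $MF_r=F_{\Omega r}$.

\begin{lemma}\label{lem:M}
For $\phi\in A_{k-1}$, $\psi\in A_k$, $G\in A_{k-1}\otimes\g$ and $r\in\cR$ we have
\begin{gather*}
M(\phi x)=-(2k+2h-2)\phi x,\qquad M\nabla\psi=-h\nabla\psi,\\
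(M+k+h)XG=-(\dv G)x-\nabla(x,G),\\
(x,F_r)=0,\qquad XF_r=0,\qquad [[u,x],F_r]=-X[u,F_r].
\end{gather*}
\end{lemma}

\begin{proof}
We have $x=F_\iota$ and $[x,z]=F_{\tau_z}$, so $Mx=-2hx$ and $M[x,z]=-h[x,z]$. By \eqref{eq:extremal} and the Leibniz rule, $[\nabla\phi,x]=-2(k-1)\phi x$. This proves the first formula. The second follows from $[L_u,L_v]=L_{[u,v]}$ and $\Omega\iota=-2h\iota$.

Expanding $X^2[v,z]$ and using \eqref{eq:extremal}, we get
\[
[[v,x],[x,z]]=(x,[v,z])x-(x,v)[x,z]-(x,z)[v,x].
\]
Hence $[\nabla\phi,[x,z]]=-(L_z\phi)x-(k-1)\phi[x,z]-(x,z)\nabla\phi$. Together with $\nabla((x,z)\phi)=(x,z)\nabla\phi-\phi[x,z]$, this gives the third formula for $G=\phi z$.

Finally, $(x,F_r)$ is the quadratic function $r$, which is zero in $A$. Applying $L_z$ to it gives $2([x,z],F_r)=0$, that is, $XF_r=0$. The last formula is then the Jacobi identity.
\end{proof}

\begin{proposition}\label{prop:step}
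Let $k\geq2$ and suppose that $A_{k+1}=0$. Then $A_k=0$, unless $h=-1$ and $k=2$. In that case $\g$ acts trivially on $A_2$.
\end{proposition}

\begin{proof}
\emph{Step 1: an identity.} Let $N\subset A_k\otimes\g$ be the sum of the images of the expressions $\phi x$, $\nabla\psi$, $XG$ and $\phi F_r$ from Lemma \ref{lem:M}. Added in this order, they give an $M$-stable filtration of $N$. The eigenvalues of $M$ on $N$ are therefore among $-2k-2h+2$, $-h$, $-k-h$ and the eigenvalues of $\Omega$ on $S^2\g$. So $M-2k$ is invertible on $N$.

Let $u$ be a second variable in $\g$, and write $\ell=(x,u)$, $U=\ad u$, $u^2=u\otimes u$. Since $A_{k+1}=0$, we have $S^{k+1}\g=S^{k-1}\g\cdot\cR$. The gradient of $\phi r$ is $2\phi F_r$ in $A_k\otimes\g$. So all gradients of polynomials of degree $k+1$ lie in $N$. In particular $\ell^ku$ lies in $N$. Put
\[
q=\frac{\Omega-2}{\Omega-2k}=\frac{1-(k-1)T_{2k}}k\in\cF,\qquad Q=F_{qu^2},\qquad G=\ell^{k-2}UQ .
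\]
Note that $qu^2$ lies in $\cR$, so $(x,G)=-\ell^{k-2}(u,XQ)=0$. Lemma \ref{lem:M} gives
\begin{align*}
(M-2k)(\ell^ku)&=k\ell^{k-1}F_{(\Omega-2)u^2},\\
(M-2k)(\ell^{k-1}Q)&=\ell^{k-1}F_{(\Omega-2)u^2}-(k-1)XG,\\
(M-2k)\Big(XG-\frac{(\dv G)x}{4k+2h-2}\Big)&=-(3k+h)XG .
\end{align*}
Thus $M-2k$ kills
\begin{equation}\label{eq:D}
D=\ell^ku-k\ell^{k-1}Q+\frac{k(k-1)}{3k+h}\Big(XG-\frac{(\dv G)x}{4k+2h-2}\Big).
\end{equation}
As $D$ lies in $N$, we conclude that $D=0$.

\smallskip
\emph{Step 2: some scalars.} Let $T\in\cF$ be a linear combination of $\Pi$ and functions of $\Omega$, and let $T[2]$ be obtained by putting $\Omega=2$, $\Pi=0$. Then $T(x,x,u,w)=T[2](x,u)(x,w)$ in $A$. If $JT$ is also such a combination, then
\begin{equation}\label{eq:y}
T(x,u,x,w)=y(T)\,(x,u)(x,w),\qquad\text{where } y(T)=\tfrac12(JT)[2].
\end{equation}
Put $\zeta=a(T_{2k})$ and $\eta=1+(k-1)\zeta/h$. From $\Omega q=2kq+\Omega-2$, \eqref{eq:J} and Lemma \ref{lem:res} we obtain
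\begin{equation}\label{eq:values}
\begin{gathered}
k\,a(q)=d+1-h(\eta-1),\qquad \kappa(q)=\eta-2,\\
2y(q)=\frac{\eta}{k+h+1},\qquad y(\Omega q)=2k\,y(q)-2 .
\end{gathered}
\end{equation}
The same lemma gives
\begin{equation}\label{eq:key}
(2k+h)\eta-(k+h+1)=\frac{k-1}h\,\big(h+(2k+h)\zeta\big)\neq0 .
\end{equation}

\smallskip
\emph{Step 3: the divergence in $u$.} For a $\g$-valued polynomial $\Phi(u)$ put $\Dv\Phi=\sum(e_i,\partial_{e^i}\Phi)$. Let $E=\partial Q/\partial u$, so that $(w,Ev)=2q(u,v,x,w)$, and let $H=[x,u]$. Then $XE=0$, so $XUE=(\ad H)E$. Also $(H,H)=2\ell^2$. Using \eqref{eq:three} we find
\begin{gather*}
\Dv(\ell^ku)=(k+d)\ell^k,\qquad \Dv(\ell^{k-1}Q)=a(q)\ell^k,\\
\Dv(XG)=\ell^{k-2}\tr((\ad H)E)=2\kappa(q)\ell^k .
\end{gather*}
In the last two formulas, the terms where the derivative falls on $\ell$ vanish, because $(x,Q)=0$ and $(x,Xv)=0$. The term where it falls on $U$ is a multiple of $\tr(X\ad Q)=2h(x,Q)=0$.

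Next, $\Dv((\dv G)x)=\delta(\dv G)$, where $\delta$ is the derivative with respect to $u$ in the direction $x$. Since $[[u,x],u]=F_{\Omega u^2}$ and $\dv(UQ)=-(u,MQ)$, we have
\[
\dv G=(k-2)\ell^{k-3}(F_{\Omega u^2},Q)-\ell^{k-2}(u,F_{\Omega qu^2}).
\]
Now $\delta\ell=0$, $\delta F_{Tu^2}=2y(T)\ell x$ and $(x,F_{Tu^2})=T[2]\ell^2$. Therefore
\[
\delta(\dv G)=\big(4(k-2)y(q)-2y(\Omega q)\big)\ell^k=(4-8y(q))\ell^k .
\]
Collecting terms, $\Dv D=c_k\ell^k$, where
\begin{align}
c_k&=k-1+h(\eta-1)+\frac{2k(k-1)}{3k+h}\Big(\eta-2-\frac{1-\eta/(k+h+1)}{2k+h-1}\Big)\notag\\
&=\frac{(k+h)(k+h-1)(2k+h+1)}{(3k+h)(2k+h-1)(k+h+1)}\,\big((2k+h)\eta-(k+h+1)\big).\label{eq:ck}
\end{align}
By \eqref{eq:nonzero} and \eqref{eq:key}, $c_k\ne0$ unless $h=-1$ and $k=2$. Since $\ell^k$ is the projection $S^k\g\to A_k$, this proves the first claim.

\smallskip
\emph{Step 4: the case $h=-1$, $k=2$.} We use instead $\Dv^z\Phi=\sum([z,e_i],\partial_{e^i}\Phi)$ for $z\in\g$. Put $\ell'=(z,H)=-L_z\ell$. For $T$ as in \eqref{eq:y} we have
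\begin{equation}\label{eq:aux}
T([x,z],u,x,u)=-y(T)\ell\ell',\qquad T(z,H,u,x)=\big(y(T)-\tfrac12T[2]\big)\ell\ell' .
\end{equation}
The first formula is $L_z$ applied to \eqref{eq:y}. The second follows from the first by invariance of $T(z,u,u,x)$ under $\ad x$, because $T(z,u,H,x)=\frac12L_uT(z,u,x,x)=\frac12T[2]\ell\ell'$.

By \eqref{eq:three}, \eqref{eq:aux} and $XF_r=0$,
\[
\Dv^z(\ell^2u)=2\ell\ell',\qquad \Dv^z(\ell Q)=-\kappa(q)\ell\ell',\qquad \Dv^z((\dv G)x)=2y(\Omega q)\ell\ell' .
\]
For the last of these, differentiate $\dv G=-(\Omega q)(u,u,x,u)$ in the direction $[x,z]$. The remaining term is
\[
\Dv^z(XG)=\tr((\ad z)X\ad Q)-\tr((\ad z)(\ad H)E).
\]
The first trace is $h(z,[x,Q])=0$. In the second, the commutator of $\ad z$ and $\ad H$ contributes a multiple of $([z,H],H)=0$. For the symmetric part, polarize the identity $\tr((\ad v)^2E)=-(\Omega Jq)(v,v,u,x)$. This gives $\Dv^z(XG)=(\Omega Jq)(z,H,u,x)$.

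Applying \eqref{eq:cross} to $Jq$, we get $J(\Omega Jq)=-\kappa(q)\Omega-2(\Omega+2h)q$. So $y(\Omega Jq)=-\kappa(q)$, while $(\Omega Jq)[2]=4y(q)$. By \eqref{eq:aux},
\[
\Dv^z(XG)=-(\kappa(q)+2y(q))\ell\ell' .
\]
Here \eqref{eq:values} reads $\kappa(q)=y(\Omega q)=\eta-2$ and $2y(q)=\eta/2$. Altogether,
\[
0=\Dv^zD=\tfrac25(3\eta-2)\,\ell\ell' .
\]
The coefficient is nonzero by \eqref{eq:key}. Hence $L_z\ell^2=0$, which means that $\g$ acts trivially on $A_2$.
\end{proof}

\begin{remark}
For an ordinary simple Lie algebra, $c_k/(k+1)$ is the ratio of the dimensions of consecutive Cartan powers, which gives a check on \eqref{eq:ck}. For $E_8$ and $k=2$ we have $h=30$ and $\eta=957/128$, and indeed $c_2/3=1763125/27000$.
\end{remark}

\begin{lemma}\label{lem:zero}
If $\Sigma\subset[-1,0]$ and $A_k=0$ for some $k$, then $0\notin\Sigma$.
\end{lemma}

\begin{proof}
Here $h=-1$. By Proposition \ref{prop:step} we have $A_3=0$, and $\g$ acts trivially on $A_2$. The cokernel $Z$ of $\Omega+2h$ on $S^2\g$ is an extension of $A_2$ by a quotient of $\one$. Since $\g=[\g,\g]$, it acts trivially on $Z$ as well.

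If $0\in\Sigma$, there is a nonzero polynomial $T$ in $\Omega$ with $\Omega T=0$. Put $T'=(J-1)T$. By \eqref{eq:cross}, $(\Omega+2h)T'=0$, so $T'$ factors through $Z$. Its image is a trivial $\g$-module and lies in the image of $\iota$. Being self-adjoint, $T'$ is a multiple of $\Pi$. By \eqref{eq:J}, $T=\frac12JT'$ is a nonzero scalar. So $\Omega=0$ on $S^2\g$, which is false.
\end{proof}

\subsection{Growth of invariants}\label{sec:growth}

The traces in this subsection are ordinary traces on finite-dimensional vector spaces.

\begin{proposition}\label{prop:growth}
The set $\Sigma$ does not consist of negative real numbers.
\end{proposition}

\begin{proof}
Suppose that all elements of $\Sigma$ are real and at most $-\varepsilon$, where $\varepsilon>0$. Write $\omega=\Omega/2h$. On $\Lambda^2\g$ it has only the eigenvalues $0$ and $-\frac12$, so all its eigenvalues on $\g\otimes\g$ are nonpositive. The Casimir operator of the Killing form acts on $\g^{\otimes n}$ as $n+2\sum_{i<j}\omega_{ij}$, and the $\omega_{ij}$ are conjugate under the symmetric group $S_n$.

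\smallskip
\emph{Step 1: Casimir eigenvalues on $\g^{\otimes n}$ are at most $n$.} Let $P$ be the generalized eigenspace for an eigenvalue $c$ in the space $\End_\g(\g^{\otimes n})$. It is stable under $S_n$ and the $\omega_{ij}$. Taking traces on $P$ gives $(c-n)\dim P=n(n-1)\tr\omega_{12}\leq0$.

\smallskip
\emph{Step 2: invariants grow fast.} Let $P_n=\Hom_\g(\g^{\otimes n},\one)$ and $I_n=\dim P_n$. The Casimir operator vanishes on $P_n$, so $\tr\omega_{12}=-I_n/(n-1)$. Decompose the first two factors as $S^2\g\oplus\g\oplus\ker\Omega$. If $I_n^+$ is the dimension of the part of $P_n$ fixed by the transposition $(12)$, we obtain
\begin{equation}\label{eq:avg}
\varepsilon I_n^++\tfrac12I_{n-1}\leq\frac{I_n}{n-1}.
\end{equation}
In particular $I_n\geq\frac{n-1}2I_{n-1}$. As $I_2>0$, we have $I_n>0$ for all $n\geq2$.

\smallskip
\emph{Step 3: most invariants are nearly skew.} Consider the irreducible $S_n$-module of a partition $\lambda$ with column lengths $\lambda'_j$. Let $m=n-\lambda'_1$ be the number of boxes outside the first column. By the content formula, the proportion of this module fixed by $(12)$ is
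\[
\frac{\binom n2+\sum_i\binom{\lambda_i}2-\sum_j\binom{\lambda'_j}2}{n(n-1)}\geq\frac{n^2-\sum_j(\lambda_j')^2}{2n(n-1)}\geq\frac m{2(n-1)} .
\]
By \eqref{eq:avg}, the average of $m$ over $P_n$, weighted by dimension, is at most $2/\varepsilon$. Fix an integer $b\geq4/\varepsilon$. Then constituents with $m\leq b$ make up at least half of $P_n$. Each of them has dimension at most $n^b$ and contains the sign representation of $S_{n-b}$. Hence
\begin{equation}\label{eq:skew}
I_n\leq2n^b\dim\Hom_\g(\Lambda^{n-b}\g\otimes\g^{\otimes b},\one).
\end{equation}

\smallskip
\emph{Step 4: there are few nearly skew invariants.} Let $\mathcal B$ be the quotient of $\Lambda\g$ by the ideal generated by $\tau(\g)\subset\Lambda^2\g$. Since $\omega(\Lambda^2\g)=\tau(\g)$, the Casimir operator acts on $\mathcal B_j$ by the scalar $j$. The powers of the ideal filter $\Lambda^{n-b}\g$, and the layers are quotients of $\mathcal B_j\otimes\g^{\otimes i}$ with $j+2i=n-b$. So the dimension in \eqref{eq:skew} is at most
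\[
\sum_{j+2i=n-b}\dim\Hom_\g(\mathcal B_j,\g^{\otimes(i+b)}).
\]
The $i$-th term is at most $I_{n-i}$. By Step 1 it vanishes unless $j\leq i+b$, that is, $3i\geq n-2b$.

For $n\geq8b$, only $n/4\leq i\leq n/2$ contribute. For such $i$, Step 2 gives $I_{n-i}\leq(4/n)^iI_n$. Now \eqref{eq:skew} yields $1\leq2n^{b+1}(4/n)^{n/4}$, which is false for large $n$.
\end{proof}

\subsection{The extremal element}

\begin{theorem}\label{thm:extremal}
After an extension there are $x,y\colon\one\to\g$ such that $(x,y)=1$ and $(\ad x)^2u=-2(x,u)x$ for $u\in\g$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:adjoin} it suffices to show that $A_k\neq0$ for all $k$. If $\Sigma\not\subset[-1,0]$, then $h\ne-1$, so the image of $\Omega-2$ contains $\iota$. Thus $A_2$ is the cokernel of $\Omega-2$ and is nonzero. Proposition \ref{prop:step} now gives the claim by induction. If $\Sigma\subset[-1,0]$ and some $A_k$ vanishes, then $\Sigma\subset[-1,0)$ by Lemma \ref{lem:zero}. This contradicts Proposition \ref{prop:growth}.
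\end{proof}

\section{Explicit description}\label{sec:explicit}

\subsection{Simple subalgebras}

After an extension, $L=\Hom(\one,\g)$ is an ordinary Lie algebra over $K$. Call $x\in L$ \emph{extremal} if $(\ad x)^2=-2(x,\cdot)x$ as an endomorphism of $\g$.

\begin{definition}
A finite-dimensional simple subalgebra $\s\subset L$ is \emph{adapted} if its long root vectors are extremal.
\end{definition}

Suppose that $e\neq0$ is extremal and belongs to an $\lie{sl}_2$-triple $(e,H,f)$. Then $(e,f)=1$ and $(\ad e)^3=0$. So $U(\lie{sl}_2)$ acts on $\g$ through a finite-dimensional quotient, and $H$ defines a grading $\g=\bigoplus_{|i|\leq2}\g_i$. Here $\g_2$ and $\g_{-2}$ are the lines spanned by $e$ and $f$, and $\ad f\colon\g_1\to\g_{-1}$ is an isomorphism.

Any finite-dimensional simple $\s\subset L$ containing such a triple is adapted. Indeed, $e$ spans the top eigenspace of $H$ in $\s$, so it is a long root vector. The map $S^2\s\to\End(\g)$ given by $x^2\mapsto(\ad x)^2+2(x,\cdot)x$ is equivariant and kills $e^2$. So it kills the square of every long root vector.

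An adapted $\s$ has a basis of extremal elements, so $U(\s)$ acts on $\g$ through a finite-dimensional quotient. Thus $\g$ has weight and isotypic decompositions under $\s$. Also $\g=\s\oplus\s^\perp$, and $(\ad e)^2$ kills $\s^\perp$.

\begin{lemma}\label{lem:sl2}
After an extension, $L$ contains an adapted $\lie{sl}_2$.
\end{lemma}

\begin{proof}
Take $x,y$ from Theorem \ref{thm:extremal}, and put $e=x$ and $H=[x,y]$. Then $[H,e]=2e$, and $z=[H,y]+2y$ commutes with $e$. We apply Morozov's argument. The operator $\ad H-j$ maps $\ker(\ad e)\cap(\ad e)^jL$ into $\ker(\ad e)\cap(\ad e)^{j+1}L$. Since $(\ad e)^3=0$, the operator $\ad H+2$ is invertible on $\ker(\ad e)$. So $f=y-(\ad H+2)^{-1}z$ completes the triple.
\end{proof}

\begin{lemma}\label{lem:levi}
Let $\s_0$ be adapted, with a long root triple $(e,H,f)$. Let $\g_\mu\subset\g_1$ be a joint eigenspace of some elements of a Cartan subalgebra of $\s_0$, one of which is $H$. If $\one^{\oplus m}$ is a summand of $\g_\mu$, then there is an adapted $\s\supset\s_0$ with $\dim\s_\mu\geq m$.
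\end{lemma}

\begin{proof}
Choose elements $x_1,\dots,x_m$ of $\g_\mu$ and $y_1,\dots,y_m$ of $\g_{-\mu}$ with $(x_i,y_j)=\delta_{ij}$. Let $\lie a\subset L$ be generated by them and $\s_0$. The elements $\exp(\ad x_i)f$ and $\exp(\ad y_i)e$ are extremal. Their components $[x_i,f]$ and $[y_i,e]$ recover $x_i$ and $y_i$ on applying $\ad e$ and $\ad f$. So $\lie a$ is generated by finitely many extremal elements, and it is finite-dimensional by Theorem \ref{thm:csuw}.

Choose a Levi subalgebra containing $\s_0$, and let $\lie r$ be the radical. Since $\lie a_2=Ke$, the subalgebra $\s_0$ lies in a single simple factor $\s$, which is adapted. The other factors commute with $\s_0$, so $\lie a_\mu=\s_\mu\oplus\lie r_\mu$.

Let $z\in\lie r_\mu$ and $y\in\lie a_{-\mu}$. Then $y=[f,y']$ with $y'=[e,y]$, and $(z,y)=([y',z],f)$. This is zero, because $[y',z]\in\lie r\cap Ke=0$. The pairing of $\lie a_\mu$ with $\lie a_{-\mu}$ has rank at least $m$, so $\dim\s_\mu\geq m$.
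\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Fix an adapted $\lie{sl}_2$. By Lemma \ref{lem:lines}, after an extension $\g_1$ is a finite sum of lines or has a summand $\one^{\oplus100}$.

\begin{center}\bf Case 1: $\g_1$ is a finite sum of lines.\end{center}

The submodule $\sum_{i\neq0}(\g_i+[\g_i,\g_{-i}])$ is an ideal containing $e$, so it equals $\g$. Hence $\g$ is a quotient of a finite sum of lines. This bounds the number of even lines that can split off $\g$. By Lemma \ref{lem:lines}, $\g$ is a finite sum of lines after an extension. It is then the base change of a finite-dimensional Lie superalgebra over $K$, which is simple and has nondegenerate Killing form. Theorem \ref{thm:kac} finishes the proof in this case.

\begin{center}\bf Case 2: $\one^{\oplus100}$ is a summand of $\g_1$.\end{center}

By Lemma \ref{lem:levi} there is an adapted subalgebra with dual Coxeter number at least $52$. It is classical. Using the inclusions $\lie{sp}_{2n}\subset\lie{sl}_{2n}\subset\lie{so}_{4n}$, we find in it an adapted $\s_0\cong\lie{sp}_{18}$. Every adapted $\s\supset\s_0$ has rank at least $9$, so it is classical.

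Take three commuting long root triples $(e_i,H_i,f_i)$ in $\s_0$; from here on, $e_1,e_2,e_3$ denote these root vectors. We index weight spaces by the eigenvalues of $H_1,H_2,H_3$. A weight with one coordinate $\pm2$ has its other coordinates zero. Put $Y=\g_{(1,1,0)}$. The Weyl group of $\s_0$ gives $Y\cong\g_{(1,0,1)}\cong\g_{(0,1,1)}$.

\smallskip
\emph{Step 1: $Y$ is a finite sum of lines.} Consider two orthogonal long roots of a classical $\s$. Their $(1,1)$-weight space has dimension $1$ in $\lie{sp}$, $2$ in $\lie{sl}$ and $4$ in $\lie{so}$. The only exception is a pair of the form $\epsilon_1\pm\epsilon_2$ in $\lie{so}$, for which the $(1,0)$-weight space is zero. The exception cannot occur for our roots when $\s\supset\s_0$, since $\s_0$ has the weight $(1,0)$. By Lemma \ref{lem:levi}, $\one^{\oplus5}$ is never a summand of $Y$. So after an extension $Y$ is a finite sum of lines.

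\smallskip
\emph{Step 2: $Y$ has no odd lines.} For $p,p'\in Y$ define $\beta$ by $[p,[f_2,p']]=\beta(p,p')e_1$. This form is nondegenerate, since $\ad f_1\ad f_2$ maps $Y$ isomorphically to its dual $\g_{(-1,-1,0)}$. Consider the operators
\[
a_p=\ad[f_1,p]\colon\g_{(1,0,1)}\to\g_{(0,1,1)},\qquad b_p=\ad[f_2,p]\colon\g_{(0,1,1)}\to\g_{(1,0,1)} .
\]
For $w\in\g_{(1,0,1)}$ put $w^-=[f_1,w]$. Then $a_pw=-[p,w^-]$. By weights, $[p,[p',w^-]]=0$ and $[f_2,w^-]=0$. Applying $\ad f_2$ to the first of these gives
\[
b_pa_{p'}w=[p,[[f_2,p'],w^-]]=\beta(p,p')w-b_{p'}a_pw .
\]
So $b_pa_{p'}+b_{p'}a_p=\beta(p,p')$. Choose $p_0\in\s_0$ of weight $(1,1,0)$ with $\beta(p_0,p_0)=2$. Then $a_{p_0}$ and $b_{p_0}$ are mutually inverse matrices. For $p,p'$ orthogonal to $p_0$, the operators $\gamma_p=b_{p_0}a_p$ therefore satisfy
\[
\gamma_p\gamma_{p'}+\gamma_{p'}\gamma_p=-\beta(p,p').
\]
If $Y$ has odd lines, choose odd vectors $p,p'$ with $\beta(p,p')\neq0$. For odd vectors the left side is the ordinary commutator of two finite matrices over $K$. Such a commutator cannot be a nonzero scalar.

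\smallskip
\emph{Step 3: the isotypic decomposition.} By Lemma \ref{lem:levi} we can now choose an adapted $\s\supset\s_0$ with $\s_{(1,1,0)}=Y$. Let $V$ be its defining representation. A nontrivial irreducible constituent of $\s^\perp$ is killed by $e_1^2$. So it is an exterior power of $V$ for $\lie{sl}$, a fundamental representation for $\lie{sp}$, or $V$ or a spin representation for $\lie{so}$. Apart from $V$ and $V^*$, each of these has the weight $(1,1,0)$, which does not occur in $\s^\perp$.

If $\s$ is symplectic we regard $V$ as odd, so that $\s=\lie{so}(V)$. We obtain an orthogonal decomposition
\[
\g=\s\oplus\lie m\oplus\lie z,\qquad
\lie m=\begin{cases}V\otimes W,&\s=\lie{so}(V),\\ (V\otimes W^*)\oplus(V^*\otimes W),&\s=\lie{sl}(V),\end{cases}
\]
where $\lie z$ is the centralizer of $\s$ and $W$ is a dualizable $R$-module. In the first case $W$ inherits a nondegenerate symmetric form.

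\smallskip
\emph{Step 4: comparison with a classical Lie algebra.} Let $\lie c$ be $\lie{so}(V\oplus W)$ or $\lie{sl}(V\oplus W)$, respectively. Give it the multiple of the trace form that agrees with $(\,,)$ on $\s$. In the second case, computing $\tr(\ad H_1)^2$ gives $\dim(V\oplus W)=h\neq0$. So the form on $\lie c$ is nondegenerate in both cases.

We have $\lie c=\s\oplus\lie m\oplus\lie z'$, with the same form on $\lie m$ after rescaling. The action on $\lie m$ identifies $\lie z'$ with $\lie{so}(W)$ or $\lie{gl}(W)$. The action of $\lie z$ on $\lie m$ therefore defines a Lie algebra map $\varrho\colon\lie z\to\lie z'$. Let $\varrho^\dagger$ be its adjoint.

In both $\g$ and $\lie c$ we have $[\lie m,\lie m]\perp\lie m$, because $V$ and $V^*$ do not occur in $(V\oplus V^*)^{\otimes2}$. By invariance of the forms, the two brackets on $\lie m$ have the same $\s$-component, and
\[
[w,w']_{\lie z}=\varrho^\dagger[w,w']_{\lie z'} .
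\]
Take $w_1,w_2,w_3\in\lie m$ whose first factors $v_1,v_2,v_3$, lying in $V$ or $V^*$, are chosen as follows: $v_1$ and $v_2$ pair to $1$, and $v_3\ne0$ pairs trivially with both. Then $[w_1,w_3]$ and $[w_2,w_3]$ lie in $\s$. By the Jacobi identity, $[[w_1,w_2],w_3]$ is the same in $\g$ and in $\lie c$. The components $[w_1,w_2]_{\lie z'}$ span $\lie z'$, and $\lie z'$ acts faithfully on the elements $w_3$. It follows that $\varrho\varrho^\dagger=1$.

Finally, $\s\oplus\lie m\oplus\varrho^\dagger(\lie z')$ is an ideal of $\g$ containing $e_1$, so $\varrho^\dagger$ is surjective. Thus $\varrho$ is an isomorphism with inverse $\varrho^\dagger$. The map $1\oplus1\oplus\varrho$ is then an isomorphism of Lie algebras $\g\to\lie c$. \qed

\subsection{The exceptional series}\label{sec:exc}

\begin{proof}[Proof of Corollary \ref{cor:exc}]
We use the Killing form, so $2h=1$. The part of bidegree $(2,2)$ in $\tr(\ad(u+v))^4$ is
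\[
6\tr((\ad u)^2(\ad v)^2)+B([u,v],[u,v]).
\]
The quartic identity therefore gives $6\Omega^2+\Omega=2c(\Pi+2)$ on $S^2\g$. Applying this to $\iota$ gives $2c(d+2)=5$. As $\Pi^2=d\,\Pi$, it follows that $\Omega$ is invertible on $S^2\g$.

The algebra generated by $\ad\g$ contains $\Omega(S^2\g)=S^2\g$. In the algebra $\g\otimes\g$, with $\iota=\sum e_i\otimes e^i$, we have
\[
\sum(u\otimes e_i+e_i\otimes u)(e^i\otimes v+v\otimes e^i)=(d+2)\,u\otimes v+(u,v)\iota .
\]
Since $d\neq-2$, the Lie algebra $\g$ is central simple, and Theorem \ref{thm:main} applies.

The seven exceptional algebras have dimensions $14$, $52$, $78$, $133$, $248$, $3$ and $8$. In the classical cases put $t=\dim X$. Then
\[
\tr(\ad x)^4=\begin{cases}2t\tr_X x^4+6(\tr_X x^2)^2&\text{on }\lie{sl}(X),\text{ where }t\neq0,\\ (t-8)\tr_X x^4+3(\tr_X x^2)^2&\text{on }\lie{so}(X).\end{cases}
\]
The case $\lie{so}(X)$ with $t=8$ gives $d=28$. Otherwise $\tr_Xx^4$ is proportional to $(\tr_Xx^2)^2$. Restrict this relation to a Cartan subalgebra. In Case 2 of the proof above it fails for $\s$, which has rank at least $9$. In Case 1 it holds only for $\lie{osp}(1|2)$, $\lie{sl}_2$ and $\lie{sl}_3$, which have dimensions $1$, $3$ and $8$.
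\end{proof}

\end{document}
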